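# Minimum Spanning Forests in O(log log n) Rounds of the Broadcast Congested Clique

Claude

*Autonomous unpublished manuscript*

## Abstract

In the broadcast congested clique, each vertex of an $n$-vertex graph knows its incident edges and sends one $O(\log n)$-bit message per round, which every other vertex receives. To our knowledge, the best published bound for minimum spanning forest in this model is the $O(\log n)$ rounds of Borůvka's algorithm. Even for connected components, it is $O(\log n/\log\log n)$. The obstacle is that a vertex can reveal only a constant number of edges per round and cannot pass its edges to idle vertices.

We give a Las Vegas algorithm that computes a minimum spanning forest in $O(\log\log n)$ rounds with high probability. Its main step lowers the degree bound of the undecided edges by a polynomial factor in a constant number of rounds. The step concentrates samples on a few random leaders, attaches each vertex to the leaders through one carefully chosen edge, and uses sparse recovery to redistribute the edges that remain.

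## 1 Introduction

The minimum spanning forest (MSF) problem is a standard test of what a distributed model can do with limited bandwidth. In the *unicast* congested clique, a vertex may send a different $O(\log n)$-bit message to each other vertex in every round. There, a sequence of papers reduced the round complexity from $O(\log\log n)$ to $O(1)$ [LPPP05, HPP+15, GP16, JN18a]. These algorithms move edges or sketches to vertices that have spare capacity.

The *broadcast* congested clique [BMN+11, DKO14] offers no such option, because a vertex must send the same message to everyone. Borůvka's algorithm still runs in $O(\log n)$ rounds. For connected components, Jurdziński and Nowicki [JN18b] improved this to $O(\log n/\log\log n)$ rounds, deterministically. We know of no published $o(\log n)$ bound for MSF.

Faster connectivity algorithms are known only with longer messages. The sketches of Ahn, Guha and McGregor [AGM12] find a spanning forest in one round with $O(\log^3 n)$ bits per vertex, which is optimal for one round [NY19, Yu21]. Deterministically, $r$ rounds suffice with $O(n^{1/r}\log n)$-bit messages [MT16]. See [RT26, HL26] for recent work on the deterministic one-round problem. This leaves the following question.

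> **Question.** With $O(\log n)$-bit broadcasts, can a minimum spanning forest be computed substantially faster than by Borůvka's algorithm?

**Technical Insights.** If every vertex publishes a few uniformly random edges, the sampling lemma of Karger, Klein and Tarjan [KKT95] reduces the density of the undecided edges by only a constant factor. We obtain a polynomial factor by concentrating the samples on a small random set of *leaders*. Each leader is then named by many neighbors, so the published edges connect the leaders of a dense region well. If the other vertices of the region attach to these leaders, the cycle rule eliminates most of its edges.

There are three difficulties.

1. A vertex may lie in many dense regions, at many weight scales, but it can publish only $O(1)$ attachments.
2. The surviving graph is sparse but may have vertices of high degree. Each edge must be assigned to an endpoint that is not overloaded, and peeling the graph layer by layer is too slow.
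3. Once degrees fall below $\operatorname{polylog} n$, the random choices will fail somewhere in the graph.

For (1), we compute a public ranking of the leaders and show that one edge per vertex suffices. Every other edge to a leader is either eliminated or charged to a leader that receives few charges. For (2), we recover a sample of the surviving graph from short sketches, and every vertex peels that sample on its own. For (3), we show that failures form small components, which Borůvka's algorithm finishes quickly.

### 1.1 Our Contributions

**Theorem 1 (Minimum Spanning Forest).** *There is a randomized algorithm in the broadcast congested clique with $O(\log n)$-bit messages after which every vertex knows the minimum spanning forest. The output is always correct, and the algorithm takes $O(\log\log n)$ rounds w.h.p.*

The same bound follows for connected components and single-linkage clustering. The algorithm rests on a degree reduction procedure. Call an edge *open* if the published edges do not join its endpoints by a path of edges that are no heavier than it.

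**Theorem 2 (Degree Reduction).** *There is a constant $c$ such that the following holds for every integer $L\ge c$. Let $B$ be a subgraph of maximum degree at most $2^L$, each edge of which is known to its endpoints. In $O(\log L)$ rounds, the vertices can publish some edges and a vertex set $X$ such that:*

1. *The open edges of $B$ with no endpoint in $X$ always form a graph of maximum degree at most $L^c$.*
2. *For every set $S$ of vertices at pairwise distance at least $5$ in $B$, we have $\Pr[S\subseteq X]\le 2^{-\Omega(L^2/\log L)|S|}$.*

We have not optimized the constants, which are large. We make no claim about deterministic algorithms.

## 2 Preliminaries

### 2.1 The Broadcast Model

The input is a simple graph $G$ on $V=[n]$ with $O(\log n)$-bit edge weights $w$. We break ties by endpoints, so weights are distinct. Each vertex knows its incident edges and their weights. Local computation is free, as is usual in this model. Logarithms are base 2, and *w.h.p.* means with probability at least $1-n^{-a}$ for any desired constant $a$. We first assume shared randomness and remove this assumption in Section 4.

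A vertex **publishes** an edge by broadcasting its endpoints and weight. The published edges form the **board** $H$. Let $\beta(x,y)$ be the minimum, over paths from $x$ to $y$ in $H$, of the largest weight on the path. We set $\beta(x,x)=-\infty$, and $\beta(x,y)=\infty$ if there is no path. Then
$$\beta(x,z)\le\max\{\beta(x,y),\beta(y,z)\}.\tag{1}$$

The *weight* of a walk in $G$ is the largest weight of its edges. A walk from $x$ to $y$ is **open** if its weight is less than $\beta(x,y)$, and **closed** otherwise. A closed walk stays closed as the board grows, and both endpoints of an edge can tell whether it is open.

A closed edge is either on the board or heaviest on a cycle of $G$. Hence, once all edges are closed, $\mathrm{MSF}(G)=\mathrm{MSF}(H)$. Our goal is to close every edge.

### 2.2 Sampling and Sparse Recovery

Fix a subgraph $B$ of maximum degree at most $2^L$, where $L$ exceeds a sufficiently large constant. The lemmas of this section are proved in Appendix A.

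**Sampling Walks.** We use the following variant of the sampling lemma of [KKT95].

**Lemma 3.** *Let $\mathcal W$ be a family of walks in $B$ with at most three edges each. A random subfamily is drawn and its edges are published. Suppose that, for every $\mathcal S\subseteq\mathcal W$, the probability that no walk of $\mathcal S$ is drawn is at most $e^{-\rho|\mathcal S|}$. Then, for every fixed $U\subseteq V$,*
$$\Pr[\text{at least $M$ walks of $\mathcal W$ with both ends in $U$ remain open}]\le 2^{4L|U|}e^{-\rho M}.$$

**Sparse Recovery.** The *$j$-core* of a graph is the largest vertex set that induces minimum degree at least $j$. The next fact is the reconstruction procedure of Becker et al. [BMN+11]. Sampling and sparse recovery were previously combined for connectivity by Holm et al. [HKT+19].

**Fact 4.** *Let $b$ be a constant, and let each vertex know its neighbors in a graph $\Sigma$. In $O(1)$ rounds, everyone can learn the $(b+1)$-core $Q$ of $\Sigma$ and all edges of $\Sigma$ with an endpoint outside $Q$.*

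Each vertex broadcasts its degree and the first $b$ power sums of its neighbors' identifiers. These determine any neighborhood of size at most $b$. Everyone repeatedly decodes such a vertex and subtracts it from its neighbors' messages.

**Tested Peeling.** Consider a directed multigraph in which each arc is *tested* independently with probability $p$. We remove vertices one at a time. An arc is *live* if the vertex it points to has not been removed. A vertex is *ready* if at most $\tau$ of its outgoing tested arcs are live. At each step we remove the ready vertex of smallest identifier, and we stop when no remaining vertex is ready. A vertex is **$M$-misjudged** if it is removed while more than $M$ of its outgoing arcs are live.

**Lemma 5.** *Suppose each vertex has at most $2^{2L}$ outgoing arcs and $pM\ge2\tau$. Fix a vertex set $S$ and the tests of all arcs that start outside $S$. The probability that every vertex of $S$ is $M$-misjudged is at most $(2^{3L}e^{-pM/8})^{|S|}$.*

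### 2.3 Scattered Failures

We handle failures by the shattering method [Beck91, BEPS16].

**Definition 6.** A random vertex set $X$ is **$r$-scattered** if $\Pr[S\subseteq X]\le2^{-\Omega(L^2)|S|}$ for every set $S$ of vertices at pairwise distance at least $r$ in $B$.

The hidden constant is absolute. When a subroutine produces a scattered set, the bound holds for every history before the subroutine starts.

**Lemma 7.**

1. *A union $X$ of $T=O(\log L)$ sets that are $r$-scattered satisfies $\Pr[S\subseteq X]\le2^{-\Omega(L^2/T)|S|}$ for the same sets $S$. In particular, a union of $O(1)$ such sets is $r$-scattered.*
2. *The set of $B$-neighbors of a $3$-scattered set is $5$-scattered.*
3. *If $X$ satisfies part 2 of Theorem 2, then w.h.p. the edges of $B$ that touch $X$ form components with at most $2^{O(L)}\log n$ vertices.*

## 3 Degree Reduction

This section proves Theorem 2 from two subroutines. Set $\alpha=1/1000$, and let $c_0$ be a sufficiently large constant.

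**Algorithm Structure.** We maintain a public set $X$ of **deferred** vertices, initially empty. An edge of $B$ is **active** if it is open and has no deferred endpoint. For a decreasing parameter $D$, we keep the following invariant.

> The active graph has maximum degree at most $D^3$. It has an orientation of out-degree at most $D$, and both endpoints know the direction of each edge.

Initially $D=2^L$ and edges are oriented by identifiers. A vertex that would violate a degree bound defers itself, so the invariant always holds.

**Subroutines.** In the first subroutine, each vertex $v$ holds a **list** $E_v$ of incident edges of $B$. For $vx\in E_v$, we call $v$ the *tail* and $x$ the *head*. Each head knows which of its edges are in which lists.

**Lemma 8 (Balancing).** *Let $d\ge L^{c_0}$. Suppose each list has at most $d$ edges and each vertex is a head in at most $d^4$ lists. Either of the following can be achieved in $O(1)$ rounds by publishing edges.*

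- *(a) Outside a $3$-scattered set, each vertex is the head of at most $d^{2+\alpha/2}$ open list edges.*
- *(b) At most $d^{1-\alpha}$ open edges of each list are marked, and both endpoints know the marks. Outside a $3$-scattered set, each vertex is the head of at most $d^{1+4.5\alpha}$ unmarked open list edges.*

The second subroutine makes the progress, measured against the maximum degree of its input.

**Lemma 9 (Thinning).** *Let $L^{3c_0}\le\Delta\le2^{2L}$. Let $K\subseteq B$ have maximum degree at most $\Delta$, with each edge known to its endpoints. In $O(1)$ rounds, the vertices can publish edges, defer a $5$-scattered set, and orient the edges of $K$ that are still active with out-degree at most $\Delta^{0.99}$. Both endpoints know the direction of each edge.*

**One Phase.** While $D\ge L^{4c_0}$, we perform these steps.

1. Apply Lemma 8(b) to the active out-edges, with $d=D$. Defer every vertex that exceeds the stated bound. The unmarked active edges now form a graph $K$ of maximum degree at most $D+D^{1+4.5\alpha}\le\Delta:=D^{1+5\alpha}$.
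2. Apply Lemma 9 to $K$, and keep the old direction of the marked edges. The out-degree is now at most $D^{1-\alpha}+\Delta^{0.99}\le 2D^{1-\alpha}\le D':=D^{1-\alpha/2}$.
3. Apply Lemma 8(a) to the active out-edges, with $d=D'$. This is allowed because $D^3\le (D')^4$. Defer every vertex that exceeds the stated bound. The maximum active degree is now at most $(D')^3$. Set $D\gets D'$.

**Proof of Theorem 2.** Each phase takes $O(1)$ rounds, restores the invariant, and multiplies $\log D$ by $1-\alpha/2$. After $O(\log L)$ phases, the maximum active degree is at most $L^{12c_0}$. The set $X$ is a union of $O(\log L)$ sets that are $5$-scattered, so Lemma 7(1) gives part 2. ∎

### 3.1 Balancing

A **wedge** is a walk $x,v,y$ formed by two distinct edges of $E_v$. Balancing first computes a public order in which each vertex has few open wedges leading to later vertices.

**Ranking.**

1. Each vertex with at least two list edges publishes a uniformly random pair of them. For the rest of the subroutine, a wedge is called open or closed according to the board at this moment.
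2. Each open wedge $x,v,y$ gives two arcs, $x\to y$ and $y\to x$, both held by $v$. Each arc is tested independently with probability $p=d^{-2-\alpha/4}$.
3. A vertex holding more than $20/\alpha$ tested arcs announces that it *overflows*. Every other vertex broadcasts its tested arcs.
4. Everyone runs tested peeling, with $\tau=L^2$, on the arcs held by non-overflowing vertices. Vertices are ranked in order of removal. Those never removed come last, in order of identifier.

**Choosing Edges.** We rank the edges of a list by their heads. A **partner** of $e\in E_v$ is a later edge of $E_v$ that forms an open wedge with $e$. Given a threshold $t$, an edge is **poor** if it has fewer than $t$ partners.

We say that $f\in E_v$ **covers** $e\in E_v$ if $f=e$, or if $w(f)<w(e)$ and their wedge is closed. Publishing $f$ closes every edge that it covers.

For part (a), we set $t=1$ and each vertex publishes its lightest poor edge. For part (b), we set $t=d^{1-4\alpha}$. Each vertex publishes $O(1)$ edges and one rank threshold, chosen so that every poor edge below the threshold is covered. Its open edges at or above the threshold are marked.

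**Analysis.** In both cases, an unmarked edge that stays open has at least $t$ partners. Each partner gives an open wedge from the head to a later vertex, and the ranking bounds the number of such wedges. Appendix B gives the choice of edges for (b) and the full proof.

### 3.2 Thinning

Thinning has two stages. The first makes the open edges sparse, and the second orients them.

**Attaching to Leaders.** Let $q=\Delta^{-2/3}$ and $d=2q\Delta$.

1. Each vertex becomes a **leader** independently with probability $q$.
2. The list $E_u$ consists of the edges of $K$ from $u$ to leaders. If there are more than $d$ of them, then $u$ is deferred and $E_u$ is empty instead.
3. Each vertex $u$ publishes three independent uniform choices, when they exist: a *first* edge of $E_u$, an edge of $K$ at $u$, and a *second* edge of $E_u$.
4. Apply Lemma 8(a) to the lists. A leader is *overloaded* if it is the head of more than $d^{2+\alpha/2}$ open list edges. Defer all $K$-neighbors of overloaded leaders.

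Let $K'$ consist of the edges of $K$ that are active after these steps.

**Lemma 10 (Density).** *For every set $A\subseteq V$ fixed before step 1,*
$$\Pr\big[A\text{ spans more than }\Delta^{0.9}|A|\text{ edges of }K'\big]\le\exp(-\Delta^{-0.9}|A|).$$

**Orienting the Survivors.** Let $p=\Delta^{-59/60}$ and $b=960$.

5. Replace each edge of $K'$ by two opposite arcs. Test each arc independently with probability $p$, using shared randomness. Let $\Sigma$ consist of the edges with at least one tested arc.
6. Use Fact 4 to learn the $(b+1)$-core $Q$ of $\Sigma$ and all edges of $\Sigma$ outside it.
7. Run tested peeling on $V\setminus Q$ with $\tau=b$. Order the vertices by removal, with $Q$ last in order of identifier. Direct each edge of $K'$ from its earlier endpoint to its later one.
8. Defer each vertex of out-degree greater than $\Delta^{0.99}$.

**Analysis.** The degree bound holds by construction, so the task is to show that the deferred set is scattered. Lemma 10 is too weak for a union bound over all vertex sets. However, a dense subgraph lies in the neighborhood of a small dominating set, and there are few such neighborhoods. This is a simple instance of the fingerprint-and-container method [KW82]. Appendix C proves Lemmas 9 and 10.

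## 4 Minimum Spanning Forests

We now prove Theorem 1. We may assume that $n$ exceeds a sufficiently large constant.

**Algorithm.** Let $c$ be the constant of Theorem 2. Set $L_1=\lceil\log n\rceil$ and $L_{i+1}=\lceil c\log L_i\rceil$. For $i=1,2,3$:

1. Let $B$ be the graph of all open edges. Apply Theorem 2 with $L=L_i$ to obtain $X$.
2. Let $Z$ be the graph of edges of $B$ that touch $X$. Publish $\mathrm{MSF}(Z)$ by Borůvka's algorithm. In each round, every vertex publishes its lightest $Z$-edge leaving its current fragment, and everyone updates the fragments.

Finally, every vertex publishes all of its open edges.

**Analysis.** Step 2 closes every edge of $Z$. After iteration $i$, the open edges therefore have maximum degree at most $L_i^c\le2^{L_{i+1}}$, as the next iteration requires. At the end all edges are closed, so every vertex knows $\mathrm{MSF}(G)=\mathrm{MSF}(H)$. This holds for every outcome of the random choices.

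The three applications of Theorem 2 take $O(\log\log n)$ rounds. In the first iteration, $X$ is nonempty with probability at most $n\cdot2^{-\Omega(\log^2n/\log\log n)}$. In the other two, $L_i=O(\log\log n)$, so by Lemma 7(3) the components of $Z$ have $\operatorname{polylog} n$ vertices w.h.p. Borůvka's algorithm then takes $O(\log\log n)$ rounds. The final step takes $O(L_3^c)=(\log\log\log n)^{O(1)}$ rounds.

**Private Randomness.** We apply Newman's argument [New91]. There are $2^{O(n^2\log n)}$ inputs, and on each the algorithm exceeds its round bound with probability at most $n^{-a}$. By a Chernoff bound and a union bound, some list of $\operatorname{poly}(n)$ random strings has, on every input, at most a $2n^{-a}$ fraction of slow executions. Fix such a list as part of the algorithm. Vertex 1 broadcasts a uniformly random index into it, which takes one round. ∎

## 5 Conclusion

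A minimum spanning forest can be computed with $O(\log\log n)$ broadcasts of $O(\log n)$ bits per vertex. Although vertices cannot pass their edges to helpers, they can direct their samples toward common leaders, and this gives polynomial progress in a constant number of rounds.

The algorithm uses only comparisons between weights. Its balancing and orientation steps may also be useful for other problems with sparse certificates, such as spanners and cut sparsifiers.

## References

- [AGM12] K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.
- [AS16] N. Alon, J. Spencer. *The Probabilistic Method*, 4th ed. Wiley, 2016.
- [Beck91] J. Beck. An algorithmic approach to the Lovász local lemma I. *Random Structures & Algorithms*, 1991.
- [BEPS16] L. Barenboim, M. Elkin, S. Pettie, J. Schneider. The locality of distributed symmetry breaking. *J. ACM*, 2016.
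- [BMN+11] F. Becker, M. Matamala, N. Nisse, I. Rapaport, K. Suchan, I. Todinca. Adding a referee to an interconnection network: What can(not) be computed in one round. IPDPS 2011.
- [DKO14] A. Drucker, F. Kuhn, R. Oshman. On the power of the congested clique model. PODC 2014.
- [Fin92] H. Finner. A generalization of Hölder's inequality and some probability inequalities. *Annals of Probability*, 1992.
- [GP16] M. Ghaffari, M. Parter. MST in log-star rounds of congested clique. PODC 2016.
- [HKT+19] J. Holm, V. King, M. Thorup, O. Zamir, U. Zwick. Random $k$-out subgraph leaves only $O(n/k)$ inter-component edges. FOCS 2019.
- [HL26] J. Holm, D. R. Lolck. Deterministic distributed graph connectivity sketching: Beating the naive sketch. arXiv:2611.32155.
- [HPP+15] J. Hegeman, G. Pandurangan, S. Pemmaraju, V. Sardeshmukh, M. Scquizzato. Toward optimal bounds in the congested clique: Graph connectivity and MST. PODC 2015.
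- [JN18a] T. Jurdziński, K. Nowicki. MST in $O(1)$ rounds of congested clique. SODA 2018.
- [JN18b] T. Jurdziński, K. Nowicki. Connectivity and minimum cut approximation in the broadcast congested clique. SIROCCO 2018.
- [KKT95] D. Karger, P. Klein, R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. *J. ACM*, 1995.
- [KW82] D. Kleitman, K. Winston. On the number of graphs without 4-cycles. *Discrete Mathematics*, 1982.
- [LPPP05] Z. Lotker, B. Patt-Shamir, E. Pavlov, D. Peleg. Minimum-weight spanning tree construction in $O(\log\log n)$ communication rounds. *SIAM J. Computing*, 2005.
- [MT16] P. Montealegre, I. Todinca. Brief announcement: Deterministic graph connectivity in the broadcast congested clique. PODC 2016.
- [New91] I. Newman. Private vs. common random bits in communication complexity. *Information Processing Letters*, 1991.
- [NY19] J. Nelson, H. Yu. Optimal lower bounds for distributed and streaming spanning forest computation. SODA 2019.
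- [RT26] P. Robinson, M. M. Tan. Polynomial lower bounds for distributed graph sketching with tiny error: Connectivity and spanning tree construction. arXiv:2609.05795.
- [Yu21] H. Yu. Tight distributed sketching lower bound for connectivity. SODA 2021.

## A Sampling and Shattering Proofs

### A.1 Probability Preliminaries

Let $Y$ be a sum of independent indicators with mean $\mu$. We use three standard bounds:

- $\Pr[Y\le\mu/2]\le e^{-\mu/8}$;
- $\Pr[Y\ge2\bar\mu]\le e^{-\bar\mu/3}$ for $\bar\mu\ge\mu$;
- $\Pr[Y\ge z]\le(e\mu/z)^z$ for $z>0$.

We also use Finner's inequality [Fin92]. Let $Y_1,Y_2,\dots$ be finitely many nonnegative functions of independent variables, where each variable affects at most $\Delta$ of the functions. Then
$$\mathbb E\prod_iY_i\le\prod_i(\mathbb E\,Y_i^\Delta)^{1/\Delta}.\tag{2}$$

Call $U\supseteq S$ **$S$-rooted** in a graph if every component of the subgraph induced by $U$ meets $S$. In a graph of maximum degree at most $\Delta$,
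$$\#\{S\text{-rooted sets of size }m\}\le(e\Delta)^m.\tag{3}$$
To see this, explore $U$ breadth-first from $S$, recording which neighbors of each vertex are newly added. The record selects at most $m$ of at most $\Delta m$ positions.

### A.2 Proofs of Lemmas 3, 5 and 7

**Proof of Lemma 3.** View each walk with both ends in $U$ as a weighted edge between its ends. For a forest $F$ of such edges, call a walk *$F$-open* if $F$ does not join its ends using edges of at most its weight.

Let $F$ be a minimum spanning forest of the drawn walks with both ends in $U$. No such drawn walk is $F$-open. Every walk within $U$ that remains open is $F$-open, because the walks of $F$ are on the board.

There are at most $2^{4L|U|}$ forests: root each tree and let every vertex specify the walk to its parent, if it has one. For a fixed forest with at least $M$ walks that are $F$-open, the probability that none is drawn is at most $e^{-\rho M}$. A union bound completes the proof. ∎

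**Proof of Lemma 5.** Suppose all vertices of $S$ are misjudged. For $x\in S$, let $c_x>M$ be its number of live outgoing arcs when it first becomes ready. This happens either at the start or when one of those arcs ceases to be live. Hence $x$ is ready exactly when it has at most $c_x$ live outgoing arcs.

For any candidate vector $(c_x)_{x\in S}$, run a shadow process that uses this last condition as the readiness rule for $S$. The shadow process does not depend on the tests of arcs starting in $S$. For the true vector, it coincides with the real process.

Thus the true vector identifies, for each $x\in S$, a set of more than $M$ arcs of which at most $\tau\le pM/2$ are tested. For a fixed vector, these sets are fixed and disjoint, so this has probability at most $e^{-pM|S|/8}$. There are at most $2^{3L|S|}$ vectors. ∎

**Proof of Lemma 7.** (1) If $S\subseteq X$, one of the $T$ sets contains at least $|S|/T$ vertices of $S$. This has probability at most $T\,2^{|S|}\,2^{-\Omega(L^2)|S|/T}$.

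(2) Let the vertices of $S$ be at pairwise distance at least $5$. There are at most $2^{L|S|}$ ways to choose a neighbor of each, and the chosen neighbors are at pairwise distance at least $3$. Take a union bound.

(3) Consider one component, and choose a maximal set $S$ of its $X$-vertices at pairwise $B$-distance at least $5$. Every vertex of the component is within distance $5$ of $S$, so the component has at most $2^{O(L)}|S|$ vertices.

Write $B^j$ for the graph joining vertices at distance at most $j$ in $B$. The $X$-vertices of the component are connected in $B^2$, and each is within distance $4$ of $S$. Hence $S$ is connected in $B^{10}$. If $|S|\ge s$, then $S$ contains a connected subset of size $s$. By (3), the probability that any such subset lies in $X$ is at most
$$n\,(e2^{11L})^s\,2^{-\Omega(L^2/\log L)s}\le n2^{-s}.$$
Take $s=\lceil(a+1)\log n\rceil$. ∎

## B Balancing Proofs

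### B.1 The Ranking

**Lemma 11.** *Outside a $3$-scattered set, each vertex has at most $d^{2+\alpha/2}$ open wedges leading to later vertices.*

*Proof.* Let $M=L^4/p$. The *tails of $x$* are the vertices whose lists have $x$ as a head. Define three exceptional sets:

- $X_1$ contains the vertices with at least $L^2$ overflowing tails.
- $X_2$ contains the vertices that are never removed.
- $X_3$ contains the $M$-misjudged vertices outside $X_1$.

Any other vertex has at most $M+L^2d\le d^{2+\alpha/2}$ open wedges to later vertices. It remains to show that each exceptional set is $3$-scattered. Fix a nonempty set $S$ of vertices at pairwise distance at least $3$. Its vertices have disjoint sets of tails.

*The set $X_1$.* Condition on step 1. Each vertex holds at most $d^2$ arcs, so vertices overflow independently with probability at most $(d^2p)^{20/\alpha}=d^{-5}$. Each vertex has at most $d^4$ tails. Therefore $\Pr[S\subseteq X_1]\le d^{-L^2|S|}$.

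*The set $X_2$.* Fix a set $U$ of size $m$. In step 1, each vertex independently draws one of at most $d^2$ wedges, so Lemma 3 applies with $\rho=d^{-2}$. Except with probability $2^{-\Omega(L^2)m}$, fewer than $d^2L^2m$ open wedges have both ends in $U$. In that case, the expected number of tested arcs inside $U$ is at most $2d^{-\alpha/4}L^2m$. Hence
$$\Pr[U\text{ contains at least }L^2m\text{ tested arcs}]\le2^{-\Omega(L^2)m}.$$

Suppose $S\subseteq X_2$, and let $U$ be the union of the components of $B^2[X_2]$ that meet $S$. Every vertex of $U$ has more than $L^2$ tested arcs into $U$. By (3), at most $(e2^{2L})^m$ sets of size $m$ are $S$-rooted in $B^2$. Summing over $m\ge|S|$ gives $\Pr[S\subseteq X_2]\le2^{-\Omega(L^2)|S|}$.

*The set $X_3$.* Condition on step 1 and on the tests of all arcs starting outside $S$. This determines which vertices overflow, except among the tails of $S$. If $S\cap X_1=\emptyset$, there are only $2^{O(L^3)|S|}$ possibilities for the set of overflowing tails of $S$.

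Each possibility defines a fixed multigraph of arcs. Apply Lemma 5 to each of these multigraphs and take a union bound:
$$\Pr[S\subseteq X_3]\le\big(2^{O(L^3)}e^{-L^4/8}\big)^{|S|}.\qquad∎$$

### B.2 Covering the Poor Edges

**Lemma 12.** *If a poor edge $e$ covers a later edge $f$, then $f$ is poor.*

*Proof.* Let $g$ be a partner of $f$, and let $x_e,x_f,x_g$ be the three heads. Then
$$\beta(x_f,x_g)>\max\{w(f),w(g)\}\ge w(f)\ge\beta(x_e,x_f).$$
By (1), $\beta(x_e,x_g)>\max\{w(f),w(g)\}\ge\max\{w(e),w(g)\}$. Also, $g$ is later than $e$. So every partner of $f$ is a partner of $e$. ∎

**Proof of Lemma 8.** (a) With $t=1$, any two poor edges form a closed wedge, since otherwise the earlier one would have a partner. The lightest poor edge therefore covers all poor edges. Every list edge that stays open has a partner, and Lemma 11 gives the bound.

(b) Fix a list. Let $P$ be its set of poor edges, and let $s=\lceil d^{1-2\alpha}\rceil$. We choose the published edges in two steps.

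First, suppose $|P|>s$. There are at most $td$ open wedges within $P$, as we see by counting each at its earlier edge. One of the $s$ lightest edges of $P$ therefore belongs to at most $2td/s\le2s$ of these wedges. Publish it, and let $R$ be the set of list edges it does not cover. If $|P|\le s$, let $R$ be the whole list. In both cases, $|R\cap P|\le3s$.

Second, let $T$ consist of the $\lfloor d^{1-\alpha}\rfloor$ latest edges of $R$, or all of $R$ if it has fewer. Consider a poor edge $e\in R\setminus T$ and an edge $f\in T$ that does not cover $e$. If their wedge is open, then $f$ is a partner of $e$. Otherwise $e$ covers $f$, and $f\in R\cap P$ by Lemma 12. So a uniformly random edge of $T$ fails to cover $e$ with probability at most
$$\frac{t+3s}{\lfloor d^{1-\alpha}\rfloor}\le d^{-\alpha/2}.$$
After $2/\alpha+1$ independent choices, the expected number of uncovered poor edges in $R\setminus T$ is less than one. Hence some $2/\alpha+1$ edges cover all of them.

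The tail publishes these edges and broadcasts the earliest head in $T$, if $T$ is nonempty. Every open edge of the list lies in $R$. An open edge therefore lies in $T$ exactly when its head is no earlier than the announced one. We mark these edges, and both endpoints can recognize them.

Every unmarked open edge has at least $t$ partners. By Lemma 11, a vertex outside the exceptional set is the head of at most $d^{2+\alpha/2}/t=d^{1+4.5\alpha}$ such edges. ∎

## C Thinning Proofs

### C.1 Density of the Open Edges

**Proof of Lemma 10.** Let $\gamma=\Delta^{-0.1}$ and $g=\lfloor\gamma\Delta/4\rfloor$. We may assume $|A|>\gamma\Delta$, since a smaller set cannot span more than $\gamma\Delta|A|$ edges.

Let $W$ be the set of leaders in $A$. For $u\in A$, let $I(u)$ contain the $g$ lightest edges of $K$ from $u$ into $A$, or all of them if there are fewer. Call $u$ *needy* if $|I(u)|=g$ and fewer than $qg/2$ of these edges lead to leaders. A *leader walk* is a walk $\ell,u,u',\ell'$ with $u\ell\in E_u$, $uu'\in K$ and $u'\ell'\in E_{u'}$.

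We first show that three events are likely.

*(E1) $|W|\le2q|A|$.* This fails with probability at most $e^{-q|A|/3}$.

*(E2) At most $\gamma|A|/4$ vertices are needy.* Each vertex is needy with probability at most $e^{-qg/8}$, and each leader coin affects at most $\Delta$ vertices. Apply (2) to
$$Y_u=\exp\!\Big(\tfrac{qg}{8\Delta}\,\mathbf 1[u\text{ is needy}]\Big),$$
for which $\mathbb E\,Y_u^\Delta\le2$. By Markov's inequality, (E2) fails with probability at most
$$2^{|A|/\Delta}\exp\!\Big(-\frac{qg\gamma|A|}{32\Delta}\Big)=\exp\big(-\Omega(\Delta^{-13/15}|A|)\big).$$

*(E3) Fewer than $40Lq|A|d^2\Delta$ open leader walks have both ends in $W$.* Condition on the leaders. Call $\ell,u,u',\ell'$ *drawn* if $u$ chooses $u\ell$ as its first edge, while $u'$ chooses $uu'$ as its $K$-edge and $u'\ell'$ as its second edge.

Fix a family $\mathcal S$ of leader walks. Let $z_u$ be the number of its walks that begin with $\ell,u$, where $u\ell$ is the first edge chosen by $u$, divided by $d\Delta$. The variables $z_u\in[0,1]$ are independent, and $\sum_u\mathbb E z_u\ge|\mathcal S|/(d^2\Delta)$.

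Given all first edges, each $u'$ independently chooses among at most $d\Delta$ pairs. So no walk of $\mathcal S$ is drawn with probability at most $\exp(-\sum_uz_u)$. Since $e^{-z}\le1-z/2$ on $[0,1]$, the expectation of this bound is at most $\exp(-|\mathcal S|/(2d^2\Delta))$.

Lemma 3 now applies with $\rho=1/(2d^2\Delta)$. Given (E1), event (E3) fails with probability at most $2^{8Lq|A|}e^{-20Lq|A|}\le e^{-q|A|}$.

The three failure probabilities sum to at most $\exp(-\Delta^{-0.9}|A|)$. Assume that all three events hold, and suppose that $A$ spans more than $\gamma\Delta|A|$ edges of $K'$.

Discard the edges that lie in some $I(u)$ or have a needy endpoint. At least $\gamma\Delta|A|/2$ edges remain. Let $uu'$ be one of them. Then $I(u)$ has $g$ edges, all lighter than $uu'$, and at least $qg/2\ge\gamma d/20$ of them lead into $W$. Since $u$ is not deferred, these edges belong to $E_u$ and their heads are not overloaded. The same holds for $u'$. We obtain at least
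$$\frac{\gamma\Delta|A|}{2}\Big(\frac{\gamma d}{20}\Big)^2=\frac{\gamma^3d^2\Delta|A|}{800}\tag{4}$$
leader walks between non-overloaded leaders of $W$ whose middle edge is open and heaviest.

In each such walk, either an outer edge or the whole walk is open. Otherwise $\beta(u,\ell)$, $\beta(\ell,\ell')$ and $\beta(\ell',u')$ are all at most $w(uu')$, and (1) shows that $uu'$ is closed.

At most $2|W|\,d^{2+\alpha/2}\,\Delta d$ of these walks have an open outer edge. Event (E3) bounds the number that are themselves open. Comparing with (4) and using (E1),
$$\gamma^3/800\le4qd^{1+\alpha/2}+40Lq=O(\Delta^{-0.33}).$$
This contradicts $\gamma^3=\Delta^{-0.3}$. ∎

### C.2 The Core of the Sample

Set $k=\Delta^{29/30}$, so that $kp=\Delta^{-1/60}$.

**Lemma 13.** *The vertices with at least $k$ neighbors in $Q$, in the graph $K'$, form a $3$-scattered set.*

*Proof.* Fix a nonempty set $S$ of vertices at pairwise distance at least $3$, and suppose each has at least $k$ such neighbors. Let $Z_0\subseteq Q$ be the set of all these neighbors, so $|Z_0|\ge k|S|$. Obtain $Z_{i+1}$ from $Z_i$ by adding all of its $\Sigma$-neighbors in $Q$.

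Let $h$ be the first index with $|Z_{h+1}|\le2|Z_h|$. Put $U=Z_{h+1}$ and $m=|U|\ge k|S|$. Every vertex of $Z_h$ has more than $b$ neighbors in $\Sigma[U]$, so $U$ spans at least $bm/4$ edges of $\Sigma$. Also, $U\cup S$ is $S$-rooted in $K$. We bound the probability of two cases.

*Case 1: $U$ spans at most $2km$ edges of $K'$.* Condition on $K'$. Its edges enter $\Sigma$ independently, each with probability at most $2p$. A fixed such set $U$ spans at least $bm/4$ edges of $\Sigma$ with probability at most
$$(16ekp/b)^{bm/4}\le\Delta^{-4m}.$$
By (3), there are at most $(m+1)2^m(e\Delta)^{2m}\le\Delta^{3m}$ candidates for $U$. The probability of this case is at most $\sum_{m\ge k|S|}\Delta^{-m}\le2^{-L^2|S|}$.

*Case 2: $U$ spans more than $2km$ edges of $K'$.* Repeatedly delete vertices of degree less than $k$ from $K'[U]$. The remaining set $U'$ spans more than $km$ edges and induces minimum degree at least $k$.

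A graph with at most $m$ vertices and minimum degree $\delta$ has a dominating set of size at most $m(1+\ln(\delta+1))/(\delta+1)$ [AS16, Theorem 1.2.2]. So $K'[U']$ has a dominating set $T$ of size $O(mL/k)$.

Join each vertex of $T$ to $S$ by a path that descends through the sets $Z_i$. Such a path uses at most one vertex of each shell $Z_i\setminus Z_{i-1}$, where $Z_i=\emptyset$ for $i<0$. Let $T^+$ be the union of $S$ and these paths.

By the choice of $h$, we have $|Z_{h-j}|\le m2^{-j}$ for all $j\ge0$. Taking $j=\lceil\log k\rceil$ gives
$$|T^+|\le|S|+m/k+(j+1)|T|=O(mL^2/k).$$
The set $T^+$ is $S$-rooted in $K$, and $K$ was fixed before step 1. By (3), there are $\exp(O(mL^3/k))$ candidates for $T^+$.

Let $A$ consist of $T^+$ and its $K$-neighbors. Since $A\supseteq U'$, it spans more than $km$ edges of $K'$. Moreover,
$$m\Delta^{-1/30}\le|A|\le(\Delta+1)|T^+|=O(mL^2\Delta^{1/30}).$$
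The upper bound gives $km>\Delta^{0.9}|A|$. Apply Lemma 10 to each candidate whose set $A$ satisfies these size bounds. The probability of this case is at most
$$\sum_{m\ge k|S|}\exp\!\Big(O(mL^3\Delta^{-29/30})-m\Delta^{-28/30}\Big)\le\exp\big(-\Omega(\Delta^{1/30})|S|\big)\le2^{-L^2|S|}.\qquad∎$$

### C.3 The Deferred Vertices

**Proof of Lemma 9.** Every step takes $O(1)$ rounds, and step 8 enforces the out-degree bound. By Lemma 7(1), it suffices to check each step that defers vertices.

In step 2, a vertex is deferred with probability at most $e^{-q\Delta/3}\le2^{-L^2}$. These events are independent for vertices at pairwise distance at least $3$.

In step 4, Lemma 8(a) applies because $d\ge L^{c_0}$ and $\Delta\le d^4$. The overloaded leaders are $3$-scattered, so their neighbors are $5$-scattered by Lemma 7(2).

For step 8, first note that the peeling removes all of $V\setminus Q$. Indeed, every nonempty subset of $V\setminus Q$ contains a vertex with at most $b$ neighbors in that subset in $\Sigma$. Let $M=L^2/p$. A vertex that is not $M$-misjudged and has fewer than $k$ neighbors in $Q$ has out-degree at most $M+k\le\Delta^{0.99}$. Lemma 13 handles the vertices with at least $k$ neighbors in $Q$.

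It remains to consider misjudged vertices. Fix $S$, and condition on $K'$ and on the tests of arcs starting outside $S$. This determines the $(b+1)$-core $Q_S$ of $\Sigma-S$. If every vertex of $S$ is misjudged, then $S\cap Q=\emptyset$, and hence $Q=Q_S$. Applying Lemma 5 to the fixed graph $K'-Q_S$ bounds the probability of this event by
$$(2^{3L}e^{-L^2/8})^{|S|}=2^{-\Omega(L^2)|S|}.\qquad∎$$
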